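\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fh}{\mathfrak{h}}
\DeclareMathOperator{\Con}{Con}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\title{Growth and amenability for semigroups of endomorphisms of projective varieties}
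\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a finitely generated semigroup of surjective endomorphisms of a projective variety in characteristic zero has polynomial growth or contains a free subsemigroup of rank two. We also show that an endomorphism with big ramification divisor is int-amplified.
\end{abstract}

\section{Introduction}

By the Tits alternative, a finitely generated linear group is virtually solvable or contains a free group of rank two. J. Okni\'nski and A. Salwa \cite{OS} found the counterpart for semigroups: a finitely generated semigroup of invertible matrices generates a virtually nilpotent group or contains a free subsemigroup of rank two. For rational maps of the sphere, the absence of free subsemigroups was related to amenability by C. Cabrera and P. Makienko \cite{CM} and by F. Pakovich \cite{Pak}. J. Bell, K. Huang, W. Peng and T. Tucker \cite{BHPT} obtained the following dichotomy:

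\medskip
\textit{A finitely generated semigroup of complex rational functions has polynomial growth or contains a free subsemigroup of rank two.}
\medskip

They proved the same for finite self-maps of abelian varieties, and asked whether the dichotomy extends to higher dimension (Question 5.2 in \cite{BHPT}). A. Beaumont \cite{Bea} gave a uniform version on the line. The closest result in higher dimension is due to Y. Zhang \cite{YZ}, who answered the question for regular polynomial endomorphisms of $\C^2$.

We answer the question for all projective varieties in characteristic zero. There is no condition on the dimension or on the singularities, the maps need not be polarized, and the semigroup need not be cancellative.

\begin{theorem}\label{th.main}
Let $X$ be an irreducible projective variety over an algebraically closed field of characteristic zero. For a finitely generated semigroup $S$ of surjective endomorphisms of $X$, the following are equivalent.
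\begin{enumerate}
\item $S$ contains no free subsemigroup of rank two.
\item There is a homomorphism from $S$ to a virtually nilpotent group whose fibers have bounded cardinality.
\item $S$ has polynomial growth.
\item $S$ has subexponential growth.
\item Every subsemigroup of $S$ is right amenable.
\end{enumerate}
\end{theorem}

Polynomial growth means that the number of elements given by words of length at most $r$ in the generators is bounded by a polynomial in $r$. Right amenability means that there is a mean on the bounded functions which is invariant under the maps $\phi(x)\mapsto\phi(xs)$. The homomorphism in (2) cannot always be chosen injective: the maps $a=z^2$ and $b=-z^2$ satisfy $a\circ a=a\circ b$.

The proof depends on a result about a single map. Following S. Meng \cite{Meng}, a surjective endomorphism $f$ is called \textit{int-amplified} if all eigenvalues of $f^*$ on the N\'eron--Severi space have modulus greater than one.

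\begin{theorem}\label{th.big}
Let $f$ be a surjective endomorphism of a normal complex projective variety. If the ramification divisor of $f$ is big, then $f$ is int-amplified.
\end{theorem}

This answers a question which S. Meng, L. Wang and T. Yang \cite{MWY} asked for smooth varieties.

Our arguments use characteristic zero in an essential way, and we do not prove the following statement.

\begin{conjecture}
Conditions (1) and (3) of Theorem \ref{th.main} are equivalent in every characteristic.
\end{conjecture}

The article is arranged as follows. Section 2 attaches a group of fractions $G$ to a semigroup without free subsemigroups and collects known facts. Theorem \ref{th.big} is proved in Section 3. To show that $G$ is virtually nilpotent we use the fibration defined by the ramification divisors of all elements of $S$. For one map this is the dynamical Iitaka fibration of S. Meng and D.-Q. Zhang \cite{MZ}. If its fibers are points, Theorem \ref{th.big} provides an int-amplified element, and this case is settled in Section 4. Otherwise the maps are unramified along the generic fiber outside a totally invariant divisor. Section 5 treats this case through the fundamental group of the fiber, and ends with the proof of Theorem \ref{th.main} by induction on the dimension.

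\section{Preliminaries}

\subsection{Semigroups without free subsemigroups}

We write $ab$ for $a\circ b$, and we adjoin the identity to all semigroups of maps. A semigroup is \textit{NF} if it has no free subsemigroup of rank two. Subsemigroups and quotients of NF semigroups are NF.

Let $S$ be an NF semigroup of dominant maps. It is right cancellative, and
\begin{equation}\label{eq.ore}
Sa\cap Sb\neq\emptyset\qquad\text{for all } a,b\in S.
\end{equation}
To see this, take a relation between two different words in $a,b$ and cancel their common suffix. Either the remaining words end in different letters, or the relation reads $w=1$ with $w$ ending in, say, $a$. In the last case $bw=b$.

Put $a\approx b$ if $ua=ub$ for some $u\in S$. By \eqref{eq.ore} this is a congruence, and the quotient is cancellative. By Ore's theorem the quotient embeds in its group of left fractions $G=G(S)$. This classical construction was applied to semigroups of rational maps in Section 3 of \cite{CM}. We use the same letter for an element of $S$ and its image in $G$.

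\medskip
\noindent\textbf{Basic facts.} Assume that $S$ is finitely generated.
\begin{enumerate}
\item Every element of $G$ is a fraction $a^{-1}b$. Two pairs $(a,b)$ give the same fraction if and only if they have a common left multiple $(ua,ub)$. Every homomorphism from $S$ to a group factors through $G$. A subgroup of finite index in $G$ is generated by finitely many elements of $S$, since $a^{-1}b=(a^k)^{-1}(a^{k-1}b)$.

\item Every linear image, over any field, of a subgroup of finite index in $G$ is virtually nilpotent. This follows from Fact 1 and the theorem of Okni\'nski and Salwa stated in the introduction.

\item Every virtually solvable quotient of $G$ is virtually nilpotent. This follows from Fact 2 and a theorem of Groves (see Theorem 1.6 and Section 5 in \cite{Bre}): \textit{a finitely generated solvable group which is not virtually nilpotent has a subgroup of finite index with a non-virtually nilpotent image in the affine group of some field.}

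\item Suppose that $S$ acts, on the left or on the right, on a complete metric space, and that the generators act by injective contractions of ratio at most $1/2$. Then there is a common fixed point. Indeed, two such contractions with different fixed points generate a free semigroup (Proposition 2.1 in \cite{Bea}).
\end{enumerate}

\subsection{Finite orbits}

Let $W$ be $\C$ or a complete discrete valuation ring, and let $S$ be an NF semigroup of dominant endomorphisms of an integral projective $W$-scheme. Let $x$ be a point, rational over the residue field of $W$, whose orbit $Sx$ is finite.

Call $y,z\in Sx$ equivalent if $u(y)=u(z)$ for some $u\in S$. By \eqref{eq.ore} this is an equivalence relation and $S$ permutes the classes. Hence $G$ permutes them too. The stabilizer of the class of $y$ is the subgroup of finite index
$$G_y=\{a^{-1}b:\ a(y)=b(y)\}.$$
We write $s_y$ for the formal germ of $s$ at $y$. A \textit{loop} is a germ $s_y$ with $y\in Sx$ and $s(y)=y$.

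\begin{lemma}\label{lm.germs}
If all loops are invertible, then there is $y\in Sx$ such that $a^{-1}b\mapsto a_y^{-1}b_y$ is a faithful action of $G_y$ on the formal neighborhood of $y$. Moreover, the fibers of $S\to G$ have at most $\#Sy$ elements.
\end{lemma}

\begin{proof}
Choose $y$ with $Sy$ minimal. Given $z\in Sy$ and $s\in S$, there is $t\in S$ with $ts(z)=z$. The loops $(ts)_z$ and $(st)_{s(z)}$ are invertible, so $s_z$ is invertible.

Thus $a_y^{-1}b_y$ is defined, and it does not change when $(a,b)$ is replaced by $(ua,ub)$. We get a homomorphism because any two fractions can be written as $a^{-1}b$ and $b^{-1}c$. It is injective because a morphism is determined by one germ. Finally, if $ua=ub$ and $a(y)=b(y)$, then $a_y=b_y$ and so $a=b$.
\end{proof}

\subsection{Endomorphisms and their factors}

Unless stated otherwise, $X$ is a normal complex projective variety of dimension $n\geq1$ with function field $K$. Let $N^1(X)$ be the real space of Cartier divisors modulo numerical equivalence. A surjective endomorphism $f$ of $X$ is finite, and $f^*$ is an automorphism of $N^1(X)$ which maps the ample cone onto itself. The ramification divisor $R_f$ is an effective Weil divisor, and
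\begin{equation}\label{eq.ram}
K_X\sim f^*K_X+R_f,\qquad R_{gf}=R_f+f^*R_g.
\end{equation}
A Weil divisor is \textit{big} if its Iitaka dimension is $n$. Equivalently, a positive multiple of it is linearly equivalent to the sum of an ample divisor and an effective one.

If $X$ is defined over a finitely generated field $k$, then the divisor class group of $X_k$ is finitely generated. This follows from the Mordell--Weil--N\'eron theorem and the theorem of the base, applied to a resolution.

The next lemma is the Chow reduction of N. Nakayama \cite{Nak}.

\begin{lemma}\label{lm.chow}
Let $\C\subset L\subset K$ be a field which is algebraically closed in $K$. There is a normal projective model $Y$ of $L$ such that every surjective endomorphism $s$ of $X$ with $s^*L\subset L$ induces a surjective endomorphism $s_Y$ of $Y$.
\end{lemma}

\begin{proof}
The closures $F_t$ of the general fibers of the rational fibration defined by $L$ are irreducible. Let $Y$ be the normalization of the closure $Y_1$ of $\{[F_t]\}$ in the Chow variety of $X$. It is a model of $L$. For general $t$ we have $s_*[F_t]=\delta[F_{s_Y(t)}]$ with $\delta$ independent of $t$. So push-forward of cycles gives a surjective morphism $Y\to\delta Y_1$. Multiplication by $\delta$ is a finite birational morphism $Y\to\delta Y_1$, hence it is the normalization. The first morphism therefore lifts to an endomorphism of $Y$, which is $s_Y$.
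\end{proof}

\subsection{Contraction groups}\label{sect.con}

Let $\Pi$ be a topologically finitely generated profinite group, and let $\Pi_i$ be the intersection of its open subgroups of index at most $i$. The $\Pi_i$ are open, normal, and stable under every endomorphism of $\Pi$.

Let $\phi$ be an injective endomorphism of $\Pi$ with open image. Looking at the finite groups $\Pi/\Pi_i$, we see that $\phi^{j!}$ converges to an idempotent endomorphism $e_\phi$. Its kernel is the \textit{contraction group}
$$\Con(\phi)=\{g\in\Pi:\ \phi^j(g)\to1\}.$$
The convergence is uniform on $\Con(\phi)$, and $\phi(\Con(\phi))=\Con(\phi)\cap\phi(\Pi)$ is open in $\Con(\phi)$. We need the following consequence of the structure theory of H. Gl\"ockner and G. Willis \cite{GW}; see C. Reid \cite{Reid} and W. van Limbeek \cite{vL}.

\begin{theorem}\label{th.GW}
If $\Con(\phi)$ is torsion free, then it is a product, over finitely many primes $\ell$, of compact open subgroups of unipotent algebraic groups over $\Q_\ell$.
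\end{theorem}

\section{Representation on numerical classes}

In this section we prove Theorem \ref{th.big}. Fix an ample Cartier divisor $H$ and an endomorphism $f$ with $R_f$ big. By \eqref{eq.ram}, the iterates of $f$ also have big ramification divisor.

Let $N^i$ be the space spanned by products of $i$ classes of $N^1(X)$, modulo the elements having zero intersection with every subvariety of dimension $i$. It has a natural rational structure. Let $\cP_i\subset N^i$ be the closure of the set of products of $i$ ample real classes. Every subvariety is a component of a complete intersection of multiples of $H$. Hence $\Theta\mapsto\Theta\cdot H^{n-i}$ is comparable to a norm on the closed convex hull of $\cP_i$.

On $N^{n-1}$ put $f_*=\deg(f)(f^*)^{-1}$. This operator preserves $\cP_{n-1}$, and $f_*\gamma\cdot D=\gamma\cdot f^*D$ for every Weil divisor $D$.

We use the theorem of Miyaoka and Mori (Theorem II.5.8 in \cite{Kol}):

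\medskip
\textit{If $C$ is a smooth projective curve in the smooth locus of $X$ with $K_X\cdot C<0$, and $A$ is a nef real divisor, then $X$ contains a rational curve $\Gamma$ with $A\cdot\Gamma\leq 2n\,(A\cdot C)/(-K_X\cdot C)$.}

\begin{lemma}\label{lm.integer}
Let $\alpha\neq0$ belong to the closed convex hull of $\cP_{n-1}$, and let $f_*\alpha=\mu\alpha$ with $\mu\geq1$. Then $\mu>1$ and some positive power of $\mu$ is an integer.
\end{lemma}

\begin{proof}
By bigness, $(1-\mu)K_X\cdot\alpha=R_f\cdot\alpha>0$. So $\mu>1$ and $K_X\cdot\alpha<0$. Consider the ample classes
$$A_k=\sum_{|j|\leq k}\frac{(f^*)^jH}{(1+j^2)\mu^{j}}.$$
The numbers $A_k\cdot\alpha$ are bounded, so there is $c>0$ with $(A_k+cK_X)\cdot\alpha<0$ for all $k$. Since $X$ is normal, $\alpha$ is a limit of positive combinations of smooth complete intersection curves in the smooth locus. For each $k$, one of these curves has negative intersection with $A_k+cK_X$. Hence there is a curve $\Gamma_k$ with $A_k\cdot\Gamma_k\leq2nc$.

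The degrees $H\cdot\Gamma_k$ are bounded, so infinitely many $\Gamma_k$ have the same numerical class $\Gamma\in N_1(X)$. Then
$$H\cdot f_*^j\Gamma\leq2nc\,(1+j^2)\mu^j\qquad\text{for all }j\in\Z.$$
All the classes $f_*^j\Gamma$ lie in the closed cone of curves, where $H$ is comparable to a norm. Therefore every eigenvalue of $f_*$ on their span has modulus $\mu$. This span is a non-zero rational subspace, so the determinant of $f_*$ on it is an integer.
\end{proof}

The following argument builds a chain of eigenclasses and uses the Hodge index theorem as in the work of T.-C. Dinh and N. Sibony \cite{DS} and of D.-Q. Zhang \cite{DQZ}. Lemma \ref{lm.integer} allows us to keep the chain rational.

\begin{proof}[Proof of Theorem \ref{th.big}]
Suppose that $f$ is not int-amplified. The Perron--Frobenius theorem for $(f^*)^{-1}$ on the nef cone gives a nef class $M\neq0$ with $f^*M=\lambda M$ and $0<\lambda\leq1$.

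Let $i$ be maximal such that $\cP_i$ contains a rational class $\Theta$ which is an eigenvector of an iterate of $f$ and satisfies $\Theta M\neq0$. The class $1\in N^0$ qualifies, and $i\leq n-1$. Replace $f$ by the iterate and write $f^*\Theta=\theta\Theta$.

Put $\gamma=\Theta H^{n-i-1}$ and $a_j=\gamma\cdot f^{j*}H$. The $a_j$ are positive rational numbers with bounded denominators, so $\mu=\limsup a_j^{1/j}\geq1$. The series
$$\sum_{j\geq0}t^jf_*^j\gamma\qquad\text{and}\qquad\sum_{j\geq0}t^j\,\Theta\, f^{j*}H$$
are vector valued rational functions defined over $\Q$, whose coefficients have norm comparable to $a_j$. By positivity both have a pole at $t=1/\mu$. Let $\alpha$ and $\Theta'$ be the leading coefficients of their expansions in powers of $1-\mu t$. Then
$$f_*\alpha=\mu\alpha,\qquad f^*\Theta'=\theta\mu\,\Theta'.$$
Lemma \ref{lm.integer} applies to $\alpha$. The ratios $a_{j+1}/a_j$ are bounded above and below, so passing to $f^k$ replaces $\mu$ by $\mu^k$. Hence we may assume that $\mu$ is an integer greater than one. Then $\Theta'$ is rational. Also $\Theta'=\lim\Theta D_k$, where the $D_k$ are positive multiples of partial sums of $\sum t^jf^{j*}H$ and so are ample. Thus $\Theta'\in\cP_{i+1}$.

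We claim that $\mu=\lambda$, which is a contradiction. If $i=n-1$, then $f_*\Theta=\mu\Theta$, and it is enough to intersect with $M$.

Let $r=n-i-2\geq0$. By maximality $\Theta'M=0$. Write $\Theta'=\Theta D$ with $D\in N^1(X)$. For ample classes $H_1,\dots,H_r$ consider the form
$$q(x,y)=\Theta H_1\cdots H_r\,xy$$
on $N^1(X)$. By the Hodge index theorem and continuity, $q$ has at most one positive square. The numbers $q(H,H)$, $q(M,H)$ and $q(D,H)$ are positive. Further,
$$q(M,M)\geq0,\qquad q(D,M)=0,\qquad q(D,D)=\lim q(D_k,D)\geq0.$$
For $c=q(D,H)/q(M,H)$, the class $D-cM$ is orthogonal to $H$ and has non-negative square. So it belongs to the kernel of $q$. Consequently the positive ratio
$$\frac{\Theta'H_1\cdots H_{r+1}}{\Theta MH_1\cdots H_{r+1}}$$
does not depend on the ample class $H_{r+1}$. By symmetry it is constant. But replacing every $H_j$ by $f^*H_j$ multiplies it by $\lambda/\mu$. This proves the claim.
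\end{proof}

\section{Representations on local rings}

In this section and the next one, $S$ is a finitely generated NF semigroup of surjective endomorphisms of $X$, and $G=G(S)$. We apply Lemma \ref{lm.germs} twice, first over $\C$ and then modulo a prime.

\begin{theorem}\label{th.intamp}
If $S$ contains an int-amplified element, then $G$ is virtually nilpotent.
\end{theorem}

Ping-pong on heights and the use of a finite orbit come from \cite{BHPT} and \cite{Bea}. The flat discs below are a version of the Fatou maps of T. Ueda \cite{Ueda}.

\begin{proof}
Let $f\in S$ be int-amplified. Let $k\subset\C$ be a finitely generated field of definition of $X$ and $S$, and let $H_1,\dots,H_r$ be very ample line bundles forming a basis of $\Pic(X_k)\otimes\Q$. Write $s^*H_i=\sum_jM(s)_{ij}H_j$. The matrices $M(s)$ are invertible and $M(st)=M(s)M(t)$.

\medskip
\noindent\textit{Step 1: reduction to contractions.}
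All eigenvalues of $M(f)$ have modulus greater than one. It is enough to check this on $\Pic^0$ (compare \cite{Meng}). Let $f_A$ be the induced map of the Albanese variety $A$, and let $D$ be ample on $A$. The ample classes $(f_A^*)^{-j}D$ have pull-backs to $X$ tending to zero. Since $X$ generates $A$, no non-zero nef class of $A$ pulls back to zero. So these classes tend to zero as Hermitian forms. Hence the eigenvalues of $f_A$ on $H_1(A,\Z)$ have modulus greater than one, and the corresponding characteristic polynomial annihilates $f^*$ on $\Pic^0(X)$.

For large $j$, consider the semigroup generated by $f^j$ and the elements $sf^j$, where $s$ runs over the generators of $S$. Its group of fractions maps onto $G$. Replacing $S$ by it, and $f$ by $f^j$, we may assume that $\|M(s)^{-1}\|\leq1/2$ for all $s\neq1$.

\medskip
\noindent\textit{Step 2: a finite orbit.}
Let $h:X(\bar k)\to\R^r$ be the vector of Moriwaki heights of the $H_i$ (see \cite{Mor}). It satisfies $h\circ s=M(s)h+O(1)$, and only finitely many points have bounded height and bounded degree over $k$. The operators $h'\mapsto M(s)^{-1}h'\circ s$ define a right action by injective contractions on the space of functions at bounded distance from $h$. By Fact 4 there is $\hat h=h+O(1)$ with $\hat h\circ s=M(s)\hat h$ for all $s\in S$.

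For $i<n$, the number
$$(f^{j*}H_1)^i\cdot H_1^{n-i}=\deg(f)^j\,H_1^i\cdot\bigl((f^*)^{-j}H_1\bigr)^{n-i}$$
is exponentially smaller than $\deg(f)^j$. So the topological degree of $f$ exceeds its other dynamical degrees. By \cite{DNT}, a meromorphic self-map of a compact K\"ahler manifold with this property has a Zariski dense set of repelling periodic points. Applying this on a resolution, we find a smooth point $x\in X$ which is a repelling fixed point of some $f^m$.

The fixed point $x$ is isolated, hence defined over $\bar k$. From $\hat h(x)=M(f)^m\hat h(x)$ we get $\hat h(x)=0$. So $\hat h$ vanishes on $Sx$, and $Sx$ is finite.

\medskip
\noindent\textit{Step 3: flat discs.}
Consider the $r$-tuples $\psi$ of continuous Hermitian metrics on the $H_i$, written additively and taken up to constants. They form a complete metric space for the uniform distance, and $\psi\mapsto M(s)^{-1}s^*\psi$ is an injective contraction. By Fact 4 there is $\psi$ with $s^*\psi=M(s)\psi$ for all $s$.

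Call a holomorphic disc $\gamma:\mathbb{D}\to X$ \textit{flat} if the local weights of $\gamma^*\psi$ are harmonic. Then $\gamma$ is flat if and only if $s\circ\gamma$ is flat. Embed $X$ in $\mathbb{P}^d$ by $H_1$. For a flat disc, $\gamma^*H_1^{-1}$ has a holomorphic section of norm one. This is a lift of $\gamma$ to a fixed compact subset of $\C^{d+1}\setminus\{0\}$, so flat discs form a normal family.

It follows that every flat disc $\gamma$ with $\gamma(0)=x$ is constant. Otherwise the first non-zero Taylor coefficient of $f^{mj}\circ\gamma$ at $0$ would be unbounded. The same holds at every point $s(x)$. Indeed, $s$ is finite and open, so a non-constant germ of disc at $s(x)$ lifts to one at $x$ after a ramified change of parameter.

\medskip
\noindent\textit{Step 4: all loops are invertible.}
Let $g\in S\setminus\{1\}$ fix $z\in Sx$. Embed the germ $(X,z)$ in $(\C^d,0)$ and extend $g$ to a holomorphic germ $\hat g$. Let $V$ be the stable manifold of $\hat g$ associated with the eigenvalues of modulus less than one.

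Let $\gamma$ be a small disc in $V\cap X$. Modulo harmonic functions, the weights of $\gamma^*\psi$ are obtained by applying $M(g)^{-j}$ to the weights of $(g^j\gamma)^*\psi$. The latter are bounded, because $g^j\gamma$ converges uniformly to $z$. Hence $\gamma$ is flat. By Step 3, the point $z$ is isolated in $V\cap X$.

So the ideal $I\subset\cO_{X,z}$ defined by $V$ has finite colength. The map $\hat g$ is transverse to $V$, which gives $\hat g^{-1}(V)=V$ as analytic germs. Thus $(g^{j*}I)\cO_{X,z}=I$, and the local degree of $g^j$ at $z$ is at most the colength of $I$ for all $j$. Therefore $g$ has local degree one at $z$. By normality $g_z$ is invertible.

\medskip
\noindent\textit{Step 5: a faithful linear representation.}
Let $y=u(x)$ be given by Lemma \ref{lm.germs}, and let $\fm$ be the maximal ideal of $\hat\cO_y$. Choose $v,w\in S$ with $vuf^m=wu$. Then $\theta=v^{-1}w$ belongs to $G_y$, and its germ satisfies $\theta_yu_x=u_xf^m_x$.

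The map $u^*:\hat\cO_y\to\hat\cO_x$ is finite and injective. By the Artin--Rees lemma, $\fm/\fm^2$ is an equivariant subquotient of $\fm_x/\fm_x^c$ for some $c$. So all eigenvalues of $\theta$ on $\fm/\fm^2$ have modulus greater than one. Hence there is $j_0\geq2$ such that, for $j\geq j_0$, the action of $\theta$ on
$$E_j=\Hom(\fm/\fm^2,\fm^j/\fm^{j+1})$$
has no eigenvalue of modulus one.

Suppose that $g\in G_y$ is trivial modulo $\fm^j$ but not modulo $\fm^{j+1}$, where $j\geq j_0$. Then $g$ defines a non-zero vector of $E_j$. For every $a\geq1$, all the iterated commutators $[g^a,\theta^a,\dots,\theta^a]$ also define non-zero vectors. So the image of $G_y$ in $GL(\hat\cO_y/\fm^{j+1})$ is not virtually nilpotent, contrary to Fact 2. Therefore $G_y$ acts faithfully on $\hat\cO_y/\fm^{j_0}$, and Fact 2 completes the proof.
\end{proof}

The second theorem removes torsion from $G$ and returns from $G$ to $S$.

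\begin{theorem}\label{th.modp}
Suppose that $G$ has a normal torsion subgroup $T$ with $G/T$ virtually nilpotent. Then $G$ is virtually nilpotent, and the fibers of $S\to G$ have bounded cardinality.
\end{theorem}

The periodic point below is found as in E. Amerik's paper \cite{Am}, and the last step follows the method of H. Bass and A. Lubotzky \cite{BL}.

\begin{proof}
Let $G_0\supset T$ be a subgroup of finite index with $G_0/T$ nilpotent. Choose $s_1,\dots,s_r\in S$ generating $G_0$, and put $f=s_1\cdots s_r$.

Spread out $X$ and the generators of $S$ over a finitely generated subring of $\C$. After localizing, the model is flat and projective with geometrically integral normal fibers, and the generators are finite and generically \'etale on each fiber. By Cassels' embedding theorem the ring embeds in $\Z_p$ for some prime $p$. We obtain a model $\cX$ over $\Z_p$ with special fiber $X_0$.

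By Hrushovski's theorem (see \cite{Var}), the points $x\in X_0(\bar\F_p)$ with $f(x)=\mathrm{Frob}^j(x)$ for some $j\geq1$ are Zariski dense. Choose one in the \'etale locus of $f$. Its $f$-orbit consists of Galois conjugates of $x$. So for some $m\geq1$ the map $f^m$ fixes $x$ and is \'etale at $x$. Let $x\in X_0(\F_q)$ and extend scalars to the Witt ring $W=W(\F_q)$. The orbit $Sx\subset X_0(\F_q)$ is finite.

For $z\in Sx$, let $e(s,z)$ be the rank of the normal domain $\hat\cO_{X_0,z}$ over $\hat\cO_{X_0,s(z)}$. This local degree is multiplicative. As in Lemma \ref{lm.germs}, the formula
$$\chi(a^{-1}b)=\log e(b,x)-\log e(a,x),\qquad a(x)=b(x),$$
defines a homomorphism $\chi:G_x\to\R$. If $g\in S$ fixes $z=u(x)$, then
\begin{equation}\label{eq.chi}
\chi(u^{-1}gu)=\log e(g,z)\geq0.
\end{equation}
Since $\chi$ vanishes on torsion and $G_0/T$ is nilpotent, the restriction of $\chi$ to $G_x\cap G_0$ extends to a homomorphism $\chi_0:G_0\to\R$. Taking for $u$ and $g$ suitable powers of $s_i$ in \eqref{eq.chi}, we get $\chi_0(s_i)\geq0$. On the other hand,
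$$m\sum_i\chi_0(s_i)=\chi(f^m)=0.$$
So $\chi_0=0$, and hence $\chi=0$. By \eqref{eq.chi} all loops have local degree one. They are invertible on $X_0$ by normality, and on $\cX$ by flatness. Lemma \ref{lm.germs} now bounds the fibers of $S\to G$ and gives a faithful action of some $G_y$ on $A=\hat\cO_{\cX,y}$.

Let $\fm$ be the maximal ideal of $A$. Since $p$ is not a zero divisor, the Artin--Rees lemma gives $c$ such that $pa\in\fm^{i+c}$ implies $a\in\fm^i$. The same implication holds for the other primes, which are units. Let $G'$ be the kernel of the action of $G_y$ on the finite ring $A/\fm^{c+2}$.

Suppose that $g\in G'$ satisfies $g^\ell=1$ with $\ell$ prime. The operator $\delta=g^*-1$ maps $\fm^i$ into $\fm^{i+c+1}$. Expanding $(1+\delta)^\ell=1$, we get
$$\ell a=-\sum_{j=2}^{\ell}\binom{\ell}{j}\delta^{j-1}a\qquad\text{for }a\in\delta(A).$$
So if such an $a$ lies in $\fm^i$, it lies in $\fm^{i+1}$. Thus $\delta=0$, and $G'$ is torsion free. Therefore $G'$ embeds in $G/T$, and $G$ is virtually nilpotent.
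\end{proof}

\section{Representations associated with unramified fibers}

\begin{theorem}\label{th.etale}
Let $\pi:X\to Y$ be a surjective morphism with connected fibers onto a normal projective variety, and let $S$ act on $Y$ so that $\pi$ is equivariant. Assume the following.
\begin{enumerate}
\item Only finitely many prime divisors which dominate $Y$ are ramified for some element of $S$.
\item The group of fractions $G_Y$ of the induced semigroup on $Y$ is virtually nilpotent.
\end{enumerate}
Then $G$ is virtually nilpotent.
\end{theorem}

The proof requires some preparation. Let $B$ be the union of the divisors in (1). By \eqref{eq.ram} we have $s^{-1}(B)\subset B$, and counting components gives $s^{-1}(B)=B$. Let $L=\C(Y)$, and let $F$ be the geometric generic fiber of $X\setminus B\to Y$. It is a normal variety over $\bar L$, of dimension $m$, say. Let $\Omega$ be the maximal algebraic extension of $\bar L(F)$ which is unramified at all prime divisors of $F$. It is Galois over $K$. Denote by
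$$\Pi\subset\Lambda$$
the groups of automorphisms of $\Spec\Omega$ over $\bar L(F)$ and over $K$, respectively. By purity of the branch locus, $\Pi$ is the \'etale fundamental group of $F_{\rm reg}$. So it is topologically finitely generated.

Every $s^*:K\to K$ extends to an automorphism of $\bar K$. Such an extension preserves $\bar L$ and induces a finite surjective morphism of schemes $F\to F$ which is unramified in codimension one. Hence it preserves $\Omega$. Thus $s$ lifts to an automorphism $\sigma$ of $\Spec\Omega$, and the set of its lifts is $\Lambda\sigma$. The conjugation
$$\phi_\sigma(g)=\sigma g\sigma^{-1}$$
is an injective endomorphism, with open image, of both $\Lambda$ and $\Pi$. The index of $\phi_\sigma(\Pi)$ in $\Pi$ is $\deg(s)/\deg(s_Y)$.

Let $\tilde S$ be the semigroup of all lifts. It satisfies \eqref{eq.ore}, so $\cG=\tilde S^{-1}\tilde S$ is a group. We give $\cG$ the topology in which $\Lambda$ is a compact open subgroup. There is a surjective homomorphism $\cG\to G$, and its kernel is the directed union
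$$\Lambda_\infty=\bigcup_{\sigma\in\tilde S}\Lambda_\sigma,\qquad\Lambda_\sigma=\sigma^{-1}\Lambda\sigma.$$
Let $\cG^v$ be the normal subgroup of $\cG$ acting trivially on $\bar L$. It maps onto the kernel of $G\to G_Y$. Indeed, an element of this kernel can be written as $a^{-1}b$ with $a_Y=b_Y$, and then $a$ and $b$ have lifts which agree on $\bar L$.

\begin{proposition}\label{pr.con}
For every $\sigma\in\tilde S$, the group $\Con(\phi_\sigma)$ is nilpotent of class at most $2m$ and is topologically generated by $2m$ elements. It is a product of pro-$\ell$ groups for primes $\ell$ dividing the degree of some generator of $S$.
\end{proposition}

\begin{proof}
Write $\phi=\phi_\sigma$, and let $f:F\to F$ be induced by $\sigma$. We first pass to a smooth variety. By purity $f$ is \'etale over $F_{\rm reg}$, so $F_{\rm reg}\subset f(F_{\rm reg})$. The open sets $f^j(F_{\rm reg})$ increase, and stabilize at some $U=f^k(F_{\rm reg})$. The closed sets $f^{-j}(F\setminus U)$ decrease and stabilize, so $f^{-1}(U)=U$ by surjectivity.

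Let $\tilde U$ be the normalization of $U$ in $\Omega$, and fix $i\geq[\Pi:\phi^k(\Pi)]$. The Galois cover $\tilde U/\Pi_i\to U$ factors as $\tilde U/\Pi_i\to U\xrightarrow{f^k}U$, and the first arrow is \'etale over $F_{\rm reg}$. So every Galois orbit contains a smooth point, and $\tilde U/\Pi_i$ is smooth. By purity, $\tilde U$ is its universal pro-\'etale cover.

Put $C=\Con(\phi)\cap\Pi_i$. We use \'etale cohomology with coefficients in $\F_\ell$, for any prime $\ell$. The map $\sigma$ acts on $\tilde U/C$, and its $j$-th iterate is isomorphic to the cover $\tilde U/\phi^j(C)\to\tilde U/C$. Since $\bigcap_j\phi^j(C)=1$, we have
$$H^*(\tilde U)=\varinjlim\bigl(H^*(\tilde U/C)\xrightarrow{\sigma^*}H^*(\tilde U/C)\xrightarrow{\sigma^*}\cdots\bigr).$$
Now $H^*(\tilde U/C)$ is the direct limit of the finite groups $H^*(\tilde U/C\Pi_j)$, $j\geq i$, and $\sigma^*$ acts on each of them. So all orbits of $\sigma^*$ are finite. It follows that $H^*(\tilde U/C)\to H^*(\tilde U)$ is surjective.

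Let $P\subset C$ be a closed subgroup. Then $H^*(\tilde U/P)\to H^*(\tilde U)$ is also surjective. Hence $P$ acts trivially on $H^*(\tilde U)$ and, as in the Leray--Hirsch theorem, the Hochschild--Serre spectral sequence
$$H^a(P,\F_\ell)\otimes H^b(\tilde U)\Longrightarrow H^{a+b}(\tilde U/P)$$
degenerates. Thus $H^a(P,\F_\ell)$ embeds in $H^a(\tilde U/P)$. But $\tilde U/P$ is a limit of varieties of dimension $m$, so
\begin{equation}\label{eq.cd}
H^a(P,\F_\ell)=0\qquad\text{for }a>2m.
\end{equation}

In particular $C$ is torsion free. A power of $\phi$ embeds $\Con(\phi)$ in $C$, so Theorem \ref{th.GW} applies. A torsion free nilpotent pro-$\ell$ group of dimension $d$ is an iterated central extension of $d$ copies of $\Z_\ell$, and its $d$-th cohomology with coefficients in $\F_\ell$ is not zero. By \eqref{eq.cd}, every factor of $\Con(\phi)$ has $d\leq2m$. Finally, if the $\ell$-factor is not trivial, then $\phi$ maps it to a proper subgroup, and so $\ell$ divides $[\Pi:\phi(\Pi)]$.
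\end{proof}

Next we define the contraction group of the whole semigroup. Put
$$N_i=\{g\in\Pi:\ \phi_\sigma(g)\in\Pi_i\text{ for some }\sigma\in\tilde S\},$$
$$N=\bigcap_iN_i,\qquad\tilde N=\bigcup_{\sigma\in\tilde S}\sigma^{-1}N\sigma.$$

\begin{lemma}\label{lm.N}
The set $\tilde N$ is a normal subgroup of $\cG$, and
\begin{equation}\label{eq.vertical}
\Lambda_\infty\cap\cG^v=\tilde N\,\Pi.
\end{equation}
There is a finite product $\mathbf{N}$ of unipotent $\ell$-adic groups, on which $\cG$ acts by automorphisms, and an equivariant embedding $\tilde N\to\mathbf{N}$ which maps $N$ onto a compact open subgroup.
\end{lemma}

\begin{proof}
By \eqref{eq.ore} the open normal subgroups $\phi_\sigma^{-1}(\Pi_i)$ of $\Pi$ form a directed family. So $N_i=\phi_{\sigma_i}^{-1}(\Pi_i)$ for some $\sigma_i$, and $\phi_\sigma^{-1}(N_i)=N_i$ for every $\sigma$. Hence $\phi_\sigma$ induces an automorphism of the finite group $\Pi/N_i$. By compactness,
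$$\Pi=N\,\phi_\sigma(\Pi),\qquad\phi_\sigma(N)=N\cap\phi_\sigma(\Pi).$$
The inclusions $\phi_\sigma(N)\subset N$ and \eqref{eq.ore} show that $\tilde N$ is a normal subgroup of $\cG$. The first equality gives $\Lambda_\sigma\cap\cG^v=\sigma^{-1}\Pi\sigma=(\sigma^{-1}N\sigma)\Pi$, and \eqref{eq.vertical} follows.

Let $e$ be the idempotent of $\phi_{\sigma_i}$ from Section \ref{sect.con}. If $g\in N_i$, then $e(g)\in\Pi_i$ and $ge(g)^{-1}\in\Con(\phi_{\sigma_i})\subset N$. So $N\Pi_i/\Pi_i$ is a quotient of $\Con(\phi_{\sigma_i})$. The bounds of Proposition \ref{pr.con} are uniform. Hence $N$ is a product of finitely many finitely generated nilpotent pro-$\ell$ groups.

The torsion subgroup of $N$ is finite, so every $\phi_{\sigma_i}$ maps it onto itself. Then it lies in every $\Pi_i$ and is trivial. Let $\mathbf{N}$ be the product of the $\ell$-adic Malcev completions of the factors of $N$. The open embeddings $\phi_\sigma|_N$ extend uniquely to automorphisms of $\mathbf{N}$. This defines an action of $\cG$, and the embedding is $\sigma^{-1}g\sigma\mapsto\phi_\sigma^{-1}(g)$.
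\end{proof}

Thus $\cG$ acts linearly on the Lie algebras $\fn_\ell$ of the factors of $\mathbf{N}$. The image of $\Lambda$ is bounded, since $\Lambda$ preserves $N$. These representations need not factor through $G$, but Fact 2 still controls them.

\begin{lemma}\label{lm.bounded}
There is a normal subgroup $G_1$ of $G$, with preimage $\cG_1$ in $\cG$, which has the following properties.
\begin{enumerate}
\item $G/G_1$ is virtually solvable.
\item $G_1$ has trivial image in $G_Y$ and acts trivially on $N^1(X)$.
\item Every compactly generated subgroup of $\cG_1$ has bounded image in each $GL(\fn_\ell)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use a standard remark. A completely reducible group of matrices over $\bar\Q_\ell$, all of whose eigenvalues have absolute value one, is bounded. Indeed, the trace form is non-degenerate on the span of the group and is bounded on pairs of elements of the group.

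Let $V$ be a composition factor of the $\cG$-module $\fn_\ell\otimes\bar\Q_\ell$. By Clifford's theorem the normal subgroup $\Lambda_\infty$ is completely reducible on $V$. Its elements are conjugate to elements of $\Lambda$, so by the remark its image is bounded. The span $\mathcal{A}$ of this image is a product of matrix algebras.

The group $\cG$ acts by conjugation on the commutant of $\mathcal{A}$, and this action factors through $G$. Let $G_V\subset G$ be its kernel. By Fact 2, $G/G_V$ is virtually nilpotent.

Let $g\in\cG$ lie over $G_V$. By the double commutant theorem, $g$ acts on $V$ as an element of $\mathcal{A}$. Conjugation by $g$ preserves a bounded spanning subset of $\mathcal{A}$. So in each matrix factor of $\mathcal{A}$, the eigenvalues of $g$ have a common absolute value. This value is a root of the absolute value of the determinant, so it is multiplicative in $g$. It equals one on $\Lambda_\infty$, and therefore on the whole preimage of $[G_V,G_V]$.

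Let $G_1$ be the intersection of the finitely many groups $[G_V,G_V]$, the kernel of $G\to G_Y$, and the kernel of the action on $N^1(X)$. Properties (1) and (2) hold. By Clifford's theorem and the remark, $\cG_1$ is bounded on every $V$. Finally, a group of block triangular matrices with bounded diagonal blocks and a bounded symmetric generating set is bounded, by the ultrametric inequality. This gives (3).
\end{proof}

\begin{definition}
A pair $(\cH,\Delta)$ is \textit{admissible} if $\Delta$ is a compact open subgroup of $\Lambda_\infty$ which is normal in the subgroup $\cH\subset\cG_1$, and $\cH/\Delta$ is finitely generated. It is \textit{vertical} if, moreover, $\Lambda\subset\Delta\subset\tilde N\Lambda$.
\end{definition}

\begin{lemma}\label{lm.pairs}
Given a finite subset of $\cG_1$ and a compact subset of $\Lambda_\infty$, there is an admissible pair $(\cH,\Delta)$, conjugate to a vertical one, such that $\cH$ contains the first set and $\Delta$ contains the second. In particular, admissible pairs are directed by inclusion.
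\end{lemma}

\begin{proof}
We have $\cG_1=\Lambda_\infty(\cG_1\cap\cG^v)$. So we may assume that the first set is a symmetric set $\{g_j\}\subset\cG_1\cap\cG^v$ and that the second one is some $\Lambda_\sigma$. Let $\cH_0$ be the group which they generate.

The commutators of $g_j$ with elements of $\Lambda_\sigma$ lie in $\Lambda_\infty\cap\cG^v$. By \eqref{eq.vertical} we get $g_j\Lambda_\sigma g_j^{-1}\subset\tilde N\Lambda_\sigma$. By compactness, there is a finite set $E\subset\tilde N$ with $g_j\Lambda_\sigma g_j^{-1}\subset E\Lambda_\sigma$ for all $j$.

Let $N'\subset\tilde N$ be generated by the $\cH_0$-conjugates of $N\cup E$. By Lemma \ref{lm.bounded} these conjugates form a bounded subset of $\mathbf{N}$. A bounded subset of a unipotent $\ell$-adic group generates a bounded subgroup, so $N$ has finite index in $N'$. Then $\Delta=N'\Lambda_\sigma$ is a compact open subgroup normalized by $\cH_0$. Take $\cH=\cH_0\Delta$. Conjugation by $\sigma$ makes this pair vertical.
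\end{proof}

We can now realize the finitely generated subgroups of $G_1$ by automorphisms of projective varieties.

\begin{proof}[Proof of Theorem \ref{th.etale}]
Let $\rho:\tilde X\to X$ be the normalization of $X$ in $\Omega$. Since the elements of $S$ are finite, $\cG$ acts on $\tilde X$ by automorphisms.

Let $(\cH,\Delta)$ be admissible, and choose $\tau\in\tilde S$ with $\Delta\subset\Lambda_\tau$. The map $\rho\tau$ induces a finite morphism $q:X_\Delta\to X$, where $X_\Delta=\tilde X/\Delta$. So $X_\Delta$ is a normal projective variety, and $\cH/\Delta$ is a subgroup of $\Aut(X_\Delta)$. Given $g\in\cH$, write $\tau g\tau^{-1}=\alpha^{-1}\beta$, where $\alpha,\beta$ lift $a,b\in S$. Then
$$a\circ q\circ g=b\circ q,$$
and $a^*=b^*$ on $N^1(X)$. It follows that $g$ preserves $q^{-1}(B)$ and fixes every class of $q^*N^1(X)$, in particular an ample class. The automorphisms of a projective variety which fix an ample numerical class form an algebraic group (see \cite{Bri}). Let $\mathbf{H}$ be the Zariski closure of $\cH/\Delta$ in this group. Its Lie algebra $\fh(\cH,\Delta)$ consists of vector fields on $X_\Delta$, which we regard as $\C$-derivations of $\Omega$.

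If $(\cH,\Delta)\subset(\cH',\Delta')$, then $\fh(\cH,\Delta)\subset\fh(\cH',\Delta')$. Indeed, the Zariski closure of the image of $\cH$ in $\mathbf{H}\times\mathbf{H}'$ maps onto $\mathbf{H}$, and the finite morphism $X_\Delta\to X_{\Delta'}$ is equivariant for it. By Lemma \ref{lm.pairs}, the union $\fh$ of all these algebras is a complex vector space. It is stable under $\cG$. The group $\Lambda_\infty$ acts trivially on it, because $\Delta$ fixes $\fh(\cH,\Delta)$ pointwise and can be taken arbitrarily large.

We claim that $\fh$ is finite dimensional. By Lemma \ref{lm.pairs} it is enough to bound $\dim\fh(\cH,\Delta)$ for vertical pairs. For such a pair there is a finite morphism $X\to X_\Delta$, whose composition with $q$ belongs to $S$, and $L\subset\C(X_\Delta)\subset K$.

For a prime divisor $D\subset X$ which does not dominate $Y$, let $m(D)$ be the index of $\ord_D(L^*)$ in $\Z$. The map $\pi$ is flat with reduced fibers over a dense open set, so $m(D)=1$ for all but finitely many $D$. Put $Z=\sum(m(D)-1)D$, which does not depend on the pair.

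Lift a vector field of $\fh(\cH,\Delta)$ to $X$. Along a prime divisor $D$, the lift has a pole of order at most $e-1$, where $e$ is the ramification index of $X\to X_\Delta$. There are three cases.
\begin{itemize}
\item If $D$ does not dominate $Y$, then $e$ divides $m(D)$.
\item If $D$ dominates $Y$ and is not contained in $B$, then $e=1$.
\item If $D\subset B$, the field is tangent to the image of $D$, so the lift has no pole.
\end{itemize}
Thus $\fh(\cH,\Delta)$ embeds in the space of sections of the reflexive sheaf $T_X(Z)$, and the claim follows.

So $\fh$ is a linear representation of $G$. Let $G_2$ be the intersection of its kernel with $G_1$. By Fact 2, $G/G_2$ is virtually solvable. Every finitely generated subgroup of $G_2$ is the image of a subgroup $\Gamma$ of some $\cH/\Delta$. This group $\Gamma$ acts trivially on the Lie algebra of $\mathbf{H}$, so $\Gamma\cap\mathbf{H}^0$ is central and of finite index in $\Gamma$. By Schur's theorem $[\Gamma,\Gamma]$ is finite.

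Hence $T=[G_2,G_2]$ is a normal torsion subgroup of $G$. The quotient $G/T$ is virtually solvable, so it is virtually nilpotent by Fact 3. Theorem \ref{th.modp} completes the proof.
\end{proof}

It remains to combine the results of Sections 3, 4 and 5.

\begin{proof}[Proof of Theorem \ref{th.main}]
(1) implies (2). The variety and the generators are defined over a finitely generated field $k$, so we may work over $\C$. Passing to the normalization, we may assume that $X$ is normal. By Theorem \ref{th.modp} it is enough to show that $G$ is virtually nilpotent. We use induction on $n=\dim X$, the case $n=0$ being trivial.

Let $\mathcal{R}$ be the set of prime divisors of $X_k$ which are ramified for some element of $S$. Consider the functions in $k(X)$ whose divisor is supported on $\mathcal{R}$. Let $L$ be the algebraic closure in $K$ of the field which they generate over $\C$. By \eqref{eq.ram}, $s^*L\subset L$ for every $s\in S$.

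Suppose that $L=K$. Then $n$ of these functions are algebraically independent. By \eqref{eq.ore} and \eqref{eq.ram}, their divisors are supported on $R_f$ for a single $f\in S$. So $R_f$ is big. By Theorem \ref{th.big} the map $f$ is int-amplified, and Theorem \ref{th.intamp} applies.

Suppose that $L\neq K$. Let $Y$ be given by Lemma \ref{lm.chow}. Then $\dim Y<n$, and $G_Y$ is virtually nilpotent by induction. An element of $\mathcal{R}$ whose components dominate $Y$ occurs in no principal divisor supported on $\mathcal{R}$. So these elements are linearly independent in the class group of $X_k$, and there are only finitely many of them. Replace $X$ by the normalization of the graph of $X\dashrightarrow Y$. The semigroup $S$ acts on this variety by surjective endomorphisms, and only finitely many prime divisors have been added. Now Theorem \ref{th.etale} applies.

(2) implies (3) because finitely generated virtually nilpotent groups have polynomial growth. Clearly (3) implies (4).

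(4) implies (5). Let $S'\subset S$ be a subsemigroup, let $E\subset S'$ be finite, and let $B_r$ be the set of products of at most $r$ elements of $E$. By (4), $\#B_{r+1}/\#B_r\to1$ along a subsequence. For $s\in E$ we have $B_rs\subset B_{r+1}$, and $\#(B_rs)=\#B_r$ by right cancellation. So along this subsequence, every weak-$*$ accumulation point of the uniform means on $B_r$ is right invariant under $E$. By compactness, some mean on $S'$ is right invariant under all of $S'$.

Finally, (5) implies (1), since a free semigroup of rank two has two disjoint left ideals and so is not right amenable.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Am} E. Amerik, \emph{Existence of non-preperiodic algebraic points for a rational self-map of infinite order}, Math. Res. Lett. \textbf{18} (2011), 251--256.

\bibitem{BL} H. Bass and A. Lubotzky, \emph{Automorphisms of groups and of schemes of finite type}, Israel J. Math. \textbf{44} (1983), 1--22.

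\bibitem{Bea} A. Beaumont, \emph{A uniform Tits alternative for endomorphisms of the projective line}, arXiv:2504.14263, to appear in Algebra \& Number Theory.

\bibitem{BHPT} J. P. Bell, K. Huang, W. Peng and T. J. Tucker, \emph{A Tits alternative for endomorphisms of the projective line}, J. Eur. Math. Soc. \textbf{26} (2024), 4903--4922.

\bibitem{Bre} E. Breuillard, \emph{On uniform exponential growth for solvable groups}, Pure Appl. Math. Q. \textbf{3} (2007), 949--967; arXiv:math/0602076.

\bibitem{Bri} M. Brion, \emph{Notes on automorphism groups of projective varieties}, lecture notes, 2018.

\bibitem{CM} C. Cabrera and P. Makienko, \emph{Amenability and measure of maximal entropy for semigroups of rational maps}, Groups Geom. Dyn. \textbf{15} (2021), 1139--1174.

\bibitem{DNT} T.-C. Dinh, V.-A. Nguy\^en and T. T. Truong, \emph{Equidistribution for meromorphic maps with dominant topological degree}, Indiana Univ. Math. J. \textbf{64} (2015), 1805--1828.

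\bibitem{DS} T.-C. Dinh and N. Sibony, \emph{Groupes commutatifs d'automorphismes d'une vari\'et\'e k\"ahl\'erienne compacte}, Duke Math. J. \textbf{123} (2004), 311--328.

\bibitem{GW} H. Gl\"ockner and G. A. Willis, \emph{Classification of the simple factors appearing in composition series of totally disconnected contraction groups}, J. Reine Angew. Math. \textbf{643} (2010), 141--169.

\bibitem{Kol} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem{vL} W. van Limbeek, \emph{Structure of normally and finitely non-co-Hopfian groups}, arXiv:1710.02179.

\bibitem{Meng} S. Meng, \emph{Building blocks of amplified endomorphisms of normal projective varieties}, Math. Z. \textbf{294} (2020), 1727--1747.

\bibitem{MWY} S. Meng, L. Wang and T. Yang, \emph{Dynamical Iitaka theory on Fano contractions}, arXiv:2506.16057.

\bibitem{MZ} S. Meng and D.-Q. Zhang, \emph{Structures theorems and applications of non-isomorphic surjective endomorphisms of smooth projective threefolds}, arXiv:2309.07005.

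\bibitem{Mor} A. Moriwaki, \emph{Arithmetic height functions over finitely generated fields}, Invent. Math. \textbf{140} (2000), 101--142.

\bibitem{Nak} N. Nakayama, \emph{Intersection sheaves over normal schemes}, J. Math. Soc. Japan \textbf{62} (2010), 487--595.

\bibitem{OS} J. Okni\'nski and A. Salwa, \emph{Generalised Tits alternative for linear semigroups}, J. Pure Appl. Algebra \textbf{103} (1995), 211--220.

\bibitem{Pak} F. Pakovich, \emph{On amenable semigroups of rational functions}, Trans. Amer. Math. Soc. \textbf{375} (2022), 7945--7979.

\bibitem{Reid} C. D. Reid, \emph{Endomorphisms of profinite groups}, Groups Geom. Dyn. \textbf{8} (2014), 553--564.

\bibitem{Ueda} T. Ueda, \emph{Critical orbits of holomorphic maps on projective spaces}, J. Geom. Anal. \textbf{8} (1998), 319--334.

\bibitem{Var} Y. Varshavsky, \emph{Intersection of a correspondence with a graph of Frobenius}, J. Algebraic Geom. \textbf{27} (2018), 1--20.

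\bibitem{DQZ} D.-Q. Zhang, \emph{A theorem of Tits type for compact K\"ahler manifolds}, Invent. Math. \textbf{176} (2009), 449--459.

\bibitem{YZ} Y. Zhang, \emph{Measure rigidity for regular polynomial endomorphisms and applications}, arXiv:2608.23749.

\end{thebibliography}

\end{document}
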